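# Grow-up rates and refined asymptotics for mean curvature flow near a singular minimal hypersurface

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a closed Riemannian manifold of dimension at least eight, a mean curvature flow of hypersurfaces may converge in infinite time to a minimal hypersurface with conical singularities. We determine the rate and the profile of this process when the cones are strictly stable and strictly minimizing. An exponentially convergent flow either converges faster than every exponential, or is asymptotic to an eigenfunction of the Jacobi operator, with some eigenvalue $\lambda>0$. Near each singular point where the leading coefficient of this eigenfunction is nonzero, the flow is eventually smooth and is modelled on a shrinking Hardt–Simon leaf. There the curvature is asymptotic to $Ke^{\lambda t/(1+\gamma)}$, where $\gamma$ depends only on the cone, while the mean curvature tends to zero. Every positive eigenvalue with such an eigenfunction at all singular points is realized by a smooth embedded flow. For strictly stable limits, the first rate is generic and holds for all mean convex flows. In the round sphere $\mathbb S^8$ we obtain the rates $e^{(k-3)(k+5)t/3}$, $k\ge4$.

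*2020 Mathematics Subject Classification:* Primary 53E10, 35B40; Secondary 53A10.

## 1. Introduction

### 1.1. Long-time behaviour of mean curvature flow

Let $(N^{n+1},g)$ be a closed Riemannian manifold. Hypersurfaces $M_t\subset N$ move by mean curvature if their normal velocity equals their mean curvature vector. The steady states are the minimal hypersurfaces. Convergence with multiplicity one to a smooth steady state is well understood, through the work of Simon [Si].

The limit need not be smooth, however. White [W1] proved that a mean convex flow either disappears or converges to stable minimal hypersurfaces, smoothly away from a singular set of dimension at most $n-7$. Singular stable examples exist for $n\ge7$, cf. [Sm]. White's theorem leaves open what happens near that set as $t\to\infty$: at which rate does the curvature grow, and with which profile?

The infinite-time singularities studied so far are of other kinds. Chen and Sun [CS] constructed flows converging with multiplicity two. Su, Tsai and Wood [STW] constructed Lagrangian flows converging to two intersecting tori, with polynomial curvature growth. Lee and Tsai [LT] found Lagrangian infinite-time singularities whose mean curvature tends to zero. In these works the limit is a union of smooth submanifolds. We know of no earlier determination of the rate for hypersurfaces converging to a limit with conical singularities.

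### 1.2. Limits with isolated singularities

We treat limits $\Sigma$ with finitely many singular points, modelled on strictly stable and strictly minimizing cones. The basic example is the Simons cone over $\mathbb S^3\times\mathbb S^3$. The regular minimizing hypercones surveyed in [Wa, §1] all have both properties. No symmetry or sign condition is imposed on the flow, and it may pass through finite-time singularities.

**Remarks 1.1.** (a) Finite-time singularities modelled on minimal cones were constructed by Velázquez [Ve], and further studied by Guo and Sesum [GS], Stolarski [St] and Huang [Hu]. Uniqueness of the tangent flow is addressed by Fang and Han [FH]. Those works concern a cone viewed as a shrinking solution, and the rates constructed are powers of the remaining time.

(b) The stationary counterpart of our problem was studied by Z. Wang [Wa]. He developed the spectral theory of the Jacobi operator on $\Sigma$, built mean convex neighbourhoods in the strictly stable case, and deduced smoothness of nearby minimal hypersurfaces from positivity of an induced Jacobi field. Our linear lemmas are close to his, and we include short proofs.

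### 1.3. Formal picture and outline of the method

Away from the singular points, $M_t$ is the graph over $\Sigma$ of a small function $w$. One expects $w\approx e^{-\lambda t}u$, where $u$ is an eigenfunction of the Jacobi operator. At distance $r$ from a singular point, $u$ is typically of order $r^{-\gamma}$. The linear approximation therefore fails where $w\approx r$, that is, at the scale
$$\rho(t)=e^{-\lambda t/(1+\gamma)}.$$
Since $\rho\rho'\to0$, the flow should be almost stationary at that scale. The natural candidates for its shape are the smooth minimal hypersurfaces of Hardt and Simon [HS], whose dilates foliate the two sides of the cone.

To justify this, we measure the distance to $\Sigma$ by one height function $F$. In the outer region it is $w$ divided by the first eigenfunction. In the inner region it is the parameter of the foliation. We show that $F$ obeys, up to a small relative error, the comparison principle of a linear heat equation on all of $\Sigma$, singular points included. This step needs no regularity of the flow. Smoothness is deduced afterwards.

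**Remark 1.2.** Several ideas are borrowed. Comparison with a scaling family of steady states is a standard route to grow-up rates for scalar equations, cf. [DGLV, KS]. Matching with an eigenfunction at the singular steady state appears in [DGLV]. Measuring distance by Hardt–Simon leaves, and excluding concentration by barriers, comes from the elliptic works [ES, Sz]. Our existence proof uses Ważewski's shooting method, as does [Ve].

Section 2 states the results. Section 3 collects facts on weak flows, the linearized operator and the height function. In Section 4 we prove the comparison principle (Subsections 4.1 and 4.2), linearize the flow (Subsection 4.3), and complete the proofs (Subsections 4.4 and 4.5).

## 2. Main results

Let $\Sigma=\partial\Omega$ for an open set $\Omega\subset N$, and let $p_1,\dots,p_J\in\Sigma$, $J\ge1$. Fix $r:N\to[0,1]$, smooth and positive away from the $p_j$, and equal to the distance to $p_j$ near $p_j$. Near $p_j$ we use normal coordinates. We assume:

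**(H1)** $\Sigma^\circ=\Sigma\setminus\{p_1,\dots,p_J\}$ is a connected, smooth, embedded minimal hypersurface, with $\Omega$ on one side and outer unit normal $\nu$.

**(H2)** Near $p_j$, $\Sigma^\circ$ is a normal graph over a nonplanar minimal cone $C_j$ with smooth embedded link. The $k$-th derivatives of the graph function are $O(r^{1+\alpha-k})$ for all $k\ge0$, with some $\alpha\in(0,1]$.

**(H3)** Each $C_j$ is strictly stable and strictly minimizing, in the sense of [HS].

The rate in (H2) is automatic for multiplicity one quadratic tangent cones [AA]. We use (H3) through the following two facts.

First, let $\psi_j>0$ be a first eigenfunction of $\Delta+|A|^2$ on the link of $C_j$. There are $\gamma_j>0$ and $\beta_j=n-2-2\gamma_j>0$ such that the Jacobi operator of the cone satisfies
$$L_{C_j}(r^{-\theta}\psi_j)=(\theta-\gamma_j)(\theta-\gamma_j-\beta_j)\,r^{-\theta-2}\psi_j .\tag{2.1}$$
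For the Simons cone, $n=7$ and $\gamma=2$.

Second, by [HS, Theorems 2.1 and 3.2], $\mathbb R^{n+1}$ is the disjoint union of minimal hypersurfaces $S_{j,a}$, $a\in\mathbb R$, with
$$S_{j,0}=C_j,\qquad s\,S_{j,a}=S_{j,\,s^{1+\gamma_j}a}\quad(s>0).$$
For $a\ne0$, the leaf $S_{j,a}$ is smooth, connected and nowhere tangent to the position vector. Near infinity it is the graph over $C_j$ of $(a+o(1))r^{-\gamma_j}\psi_j$.

Let $L=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$ on $\Sigma^\circ$. We call $\lambda$ an *eigenvalue* if $Lu+\lambda u=0$ has a solution $u\not\equiv0$ that is $O(r^{-\gamma_j})$ near each $p_j$. By Subsection 3.2, the eigenvalues form a sequence $\lambda_1<\lambda_2<\dots\to\infty$, and every eigenfunction satisfies
$$u=(a_j(u)+o(1))\,r^{-\gamma_j}\psi_j\quad\text{at }p_j$$
for some numbers $a_j(u)$. These are all nonzero if $\lambda=\lambda_1$.

By a *flow* we mean a unit-regular integral Brakke flow $(\mathfrak m_t)$. Smooth flows are examples. We write $M_t$ for the time $t$ slice of its space-time support. The flow *converges to* $\Sigma$ if $\mathfrak m_t\rightharpoonup\mathcal H^n|_\Sigma$ as $t\to\infty$. Then
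$$d(t):=\sup_{M_t}\operatorname{dist}(\cdot,\Sigma)\to0,$$
and over each compact subset of $\Sigma^\circ$, $M_t$ is eventually the normal graph of a smooth function $w(\cdot,t)$.

**Theorem 2.1.** *Assume (H1)–(H3) and let a flow converge to $\Sigma$. Suppose that $0$ is not an eigenvalue, or that $d(t)$ decays exponentially. Then either $d(t)$ decays faster than every exponential, or there is an eigenfunction $u$, with eigenvalue $\lambda>0$, such that the following hold as $t\to\infty$. Here $a_j=a_j(u)$ and $\rho_j(t)=e^{-\lambda t/(1+\gamma_j)}$.*

*(i) (Outer expansion.) $e^{\lambda t}w(\cdot,t)\to u$ in $C^\infty_{\rm loc}(\Sigma^\circ)$.*

*(ii) (Inner expansion.) At $p_j$, the dilates $\rho_j(t)^{-1}M_t$ converge to $S_{j,a_j}$, smoothly and with multiplicity one on its regular part.*

*(iii) If $a_j\neq0$, then for large $t$ the flow is smooth in a fixed ball $B$ around $p_j$, and*
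$$\sup_{M_t\cap B}|A|=\Big(\max_{S_{j,a_j}}|A|+o(1)\Big)e^{\lambda t/(1+\gamma_j)},\qquad \sup_{M_t\cap B}|H|\to0 .$$

In particular, if all $a_j\ne0$ and $\gamma_*=\min_j\gamma_j$, then the flow is eventually smooth and, for some $K>0$,
$$\max_{M_t}|A|=(K+o(1))\,e^{\lambda t/(1+\gamma_*)},\qquad\max_{M_t}|H|\to0.\tag{2.2}$$

**Corollary 2.2.** *Assume in addition that $\Sigma$ is strictly stable, that is, $\lambda_1>0$.*

*(i) In any family of pairwise disjoint flows converging to $\Sigma$, all members but at most one are eventually smooth and satisfy (2.2) with $\lambda=\lambda_1$.*

*(ii) This conclusion holds for every flow that converges to $\Sigma$ and is disjoint from it. In particular, it holds for every strictly mean convex flow converging to $\Sigma$.*

The converse needs neither stability nor nondegeneracy.

**Theorem 2.3.** *Assume (H1)–(H3). Let $\lambda>0$ have an eigenfunction with $a_j\ne0$ for all $j$. Then there is a smooth flow of closed embedded hypersurfaces, defined for all $t\geq0$, that converges to $\Sigma$ and satisfies (2.2). If $\lambda=\lambda_1$, this holds for a nonempty $C^\infty$-open set of initial hypersurfaces.*

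**Corollary 2.4.** *Let $C\subset\mathbb R^{n+1}$ be a cone as in (H2)–(H3), with exponent $\gamma$. For every integer $k>1+\gamma$, there is a smooth embedded flow in the round unit sphere $\mathbb S^{n+1}$ that converges to $(C\times\mathbb R)\cap\mathbb S^{n+1}$ and satisfies (2.2) with*
$$\lambda=(k-1-\gamma)(k+n-\gamma).$$
*For the Simons cone, $\max_{M_t}|A|\sim K e^{(k-3)(k+5)t/3}$, $k=4,5,\dots$*

**Remarks 2.5.** (a) Strictly stable examples arise by a familiar device, cf. [Sm]. In Corollary 2.4, multiply the round metric by $1+K\zeta\operatorname{dist}(\cdot,\Sigma)^2$. Here $\zeta\ge0$ is a cutoff supported near $\Sigma^\circ$, equal to $1$ on $\Sigma$ outside two small balls around the poles. This keeps $\Sigma$ minimal and replaces $L$ by $L-nK\zeta$, so $\lambda_1>0$ for large $K$.

(b) We do not determine the curvature at a point with $a_j=0$. We do not analyse superexponential convergence, nor the slow convergence that may occur when $0$ is an eigenvalue. None of these cases arises in Corollary 2.2(ii).

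## 3. Preliminaries

We drop the index $j$ when working near one singular point, and write $B_s=B_s(p_j)$. We fix $\eta\in(0,1)$ with $\eta<\min_j\beta_j$, and a small radius $r_0>0$.

### 3.1. Weak flows and maximum principles

A Brakke flow is *unit-regular* if it is smooth in a space-time neighbourhood of each point of Gaussian density one. Each smooth closed embedded hypersurface generates such a flow, which agrees with the classical solution while the latter exists.

Sequences of flows with locally bounded mass subconverge to flows, and their supports converge as well. The convergence is smooth wherever the limit is smooth with multiplicity one. These facts also hold for smoothly converging ambient metrics. See [Il, W2] and [SW, §4].

Let $\operatorname{tr}_n$ denote the sum of the $n$ smallest eigenvalues. We use two maximum principles.

**(MP1)** If a smooth function $h(X,t)$, restricted to the part $t\le t_*$ of the support of a flow, has a local maximum at $(X_*,t_*)$, and $t_*$ is not the initial time, then $h_t\ge\operatorname{tr}_n\nabla^2h$ there. This is the test function form of the avoidance principle [Il, §10], [HW].

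**(MP2)** Let $Z$ be relatively closed in an open subset of $\mathbb R^{n+1}$. Suppose that $\operatorname{tr}_n\nabla^2h\le0$ at every local maximum of $h|_Z$, for every smooth $h$. If $Z$ touches a smooth minimal hypersurface from one side, then it contains a neighbourhood of the contact point in that hypersurface [W3, Theorem 7.3].

**Lemma 3.1.** *Let $S$ be $\Sigma$ or one of the $S_{j,a}$. Suppose that a sequence of flows converges, on an open time interval, to a flow supported in $S$. Then the limit is $m(t)\mathcal H^n|_S$ for a.e. $t$, with $m$ integer valued and nonincreasing. If $m\le1$, then $m\equiv0$ or $m\equiv1$. In the second case the convergence is smooth on the regular part of $S$.*

*Proof.* For a.e. $t$, the limit is an integral varifold whose mean curvature vector is locally square integrable and normal [Br]. The regular part of $S$ is connected, so the constancy theorem gives the stated form. Since $S$ is minimal, Brakke's inequality says that $m$ is nonincreasing. A drop from $1$ to $0$ would violate unit regularity. ∎

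### 3.2. The linearized operator

By separation of variables and (2.1),
$$L_Cu=0\ \text{ and }\ |u|\le Cr^{-\gamma}\ \text{ on the whole punctured cone}\quad\Longrightarrow\quad u\in\mathbb R\,r^{-\gamma}\psi.\tag{3.1}$$

**Lemma 3.2.** *There are $\lambda_1\in\mathbb R$ and $\phi>0$ on $\Sigma^\circ$ with $L\phi+\lambda_1\phi=0$ and $\phi=(b_j+o(1))r^{-\gamma_j}\psi_j$ at $p_j$, where $b_j>0$. This expansion may be differentiated.*

*Proof.* By (H2), near $p_j$ we have
$$L-L_C=O(r^\alpha)\nabla^2+O(r^{\alpha-1})\nabla+O(r^{\alpha-2}).$$
Put $\phi^\pm=(1\mp r^{\alpha/2})r^{-\gamma}\psi$. For bounded $\lambda$ and small $r$, (2.1) gives
$$(L+\lambda)\phi^+<0<(L+\lambda)\phi^-,\qquad (L+\lambda)(r^{-\gamma-\eta}\psi)<0.$$
A positive extension of $\phi^+$ to $\Sigma^\circ$ satisfies $L\phi^+\le C\phi^+$. Hence the first Dirichlet eigenvalues of $-L$ on $\{r>s\}$ decrease to a finite limit $\lambda_1$ as $s\to0$.

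Normalize the corresponding positive eigenfunctions $\phi_s$ at a fixed point. By Harnack's inequality they subconverge to a positive solution $\phi$. The maximum principle for $\phi_s/\phi^+$ gives $\phi\le C\phi^+$ near $p_j$. It also gives $\phi\ge c\phi^--\delta r^{-\gamma-\eta}\psi$ for all $\delta>0$, with $c>0$ fixed. Thus $\phi$ is comparable to $r^{-\gamma}$.

Schauder estimates now give $L_C\phi=O(r^{\alpha-\gamma-2})$. The $\psi$-component $q(r)$ of $r^\gamma\phi$ is bounded and satisfies $(r^{1+\beta}q')'=O(r^{\alpha+\beta-1})$. So $q'=O(r^{\alpha-1})$, and $q$ has a positive limit. Applying (3.1) to blow-up limits of $\phi$ completes the proof. ∎

Our statements do not depend on the normalization of $\psi_j$, so we assume $b_j=1$. Define
$$\mathcal Lv=\phi^{-1}L(\phi v)=\phi^{-2}\operatorname{div}(\phi^2\nabla v)-\lambda_1v .$$
Lemma 3.2 gives $\mathcal Lr^b=(b(b+\beta)+o(1))r^{b-2}$ at $p_j$. Therefore, for some $c_0>0$,
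$$\mathcal Lr^2\ge3,\qquad \mathcal Lr^{-\eta}\le-c_0r^{-\eta-2}\qquad\text{for }r\le r_0.\tag{3.2}$$
All $L^p$ norms below refer to the finite measure $\phi^2d\mathcal H^n$. We realize $\mathcal L$ in $L^2$ by the Friedrichs extension from $C_c^\infty(\Sigma^\circ)$.

**Lemma 3.3.** *(i) The semigroup $e^{t(\mathcal L+\lambda_1)}$ is contractive in $L^1$ and $L^\infty$. For $t>0$ it is bounded from $L^1$ to $L^\infty$. The spectrum of $\mathcal L$ is discrete.*

*(ii) Every bounded classical solution of $v_t=\mathcal Lv$ on $\Sigma^\circ\times(t_1,t_2)$ evolves by the semigroup $e^{t\mathcal L}$, and extends continuously to $\Sigma\times(t_1,t_2)$.*

*Proof.* (i) Contractivity holds because $\int|\nabla v|^2\phi^2$ is a Dirichlet form. Near $p_j$ the measure is comparable to $r^{1+\beta}dr\,d\omega$. Since $\beta>0$, Hardy's inequality gives
$$\|v/r\|_2\le C(\|\nabla v\|_2+\|v\|_2).$$
Let $q=2n/(n-2)$. On an annulus where $r\approx s$, the rescaled Sobolev inequality reads
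$$\|v\|_q^2\le Cs^{2-2(\beta+2)/n}\big(\|\nabla v\|_2^2+\|v/r\|_2^2\big).$$
The power of $s$ is positive. Summing over dyadic annuli gives a global Sobolev inequality. This implies the $L^1$–$L^\infty$ bound, and then discreteness because the measure is finite [Da, Chapter 2].

(ii) By (3.2), $e^{Ct}r^{-\eta}$ is a supersolution that tends to infinity at the $p_j$. So bounded solutions are determined by their initial values, which proves the first assertion.

By (i), $v_t=\mathcal Lv$ is then bounded, locally uniformly in time. Fix $t$. By (3.1), every blow-up limit of $v(\cdot,t)$ at $p_j$ is constant. Hence its oscillation on $\partial B_s$ tends to zero with $s$. For large $C$ and all $\delta>0$, the functions $\pm v+Cr^2-\delta r^{-\eta}$ are subsolutions of $\mathcal L+\lambda_1$ near $p_j$. So the oscillation on $B_s$ exceeds that on $\partial B_s$ by at most $2Cs^2$. Together with the bound on $v_t$, this gives continuity. ∎

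It follows that the eigenfunctions of Section 2 are exactly the products $u=\phi v$, with $v$ an eigenfunction of $-\mathcal L$, and that $a_j(u)=v(p_j)$. The first eigenspace of $-\mathcal L$ consists of the constants.

The spectral projections act boundedly on $L^1$. If $P_\kappa$ denotes the projection onto the eigenvalues below $\kappa$, then Lemma 3.3(i) gives
$$\|e^{t\mathcal L}(1-P_\kappa)\|_{L^1\to L^1}\le Ce^{-\kappa t},\qquad t\geq0.\tag{3.3}$$
Continuous functions on $\Sigma$ will be extended continuously to $N$ without comment.

### 3.3. The height function

For small $\kappa_0>0$, the Fermi coordinates $X=\exp_x(z\nu(x))$ are defined for $x\in\Sigma^\circ$ and $|z|<\kappa_0r(x)$. Put
$$[w]=|w|+r|\nabla w|+r^2|\nabla^2w|.$$
By Taylor's formula and scaling, the equation for a graph $z=w(x,t)$ moving by mean curvature is
$$w_t=Lw+Q(w),\qquad |Q(w)|\le Cr^{-3}[w]^2\quad\text{if }[w]\le\kappa_0r.\tag{3.4}$$

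Define $f_j:\mathbb R^{n+1}\to\mathbb R$ by $f_j=a$ on $S_{j,a}$. This function is continuous and homogeneous of degree $1+\gamma_j$. Let $\mathcal T=\{|z|<\kappa_0r(x)^{1+\alpha/2}\}$, and set
$$F=\begin{cases}z/\phi(x)&\text{in }\mathcal T,\\ f_j&\text{in }B_{r_0}(p_j)\setminus\mathcal T,\\ \pm1&\text{elsewhere, according to the side of }\Sigma.\end{cases}$$
We will not need $F$ to be continuous. It has the following properties:
$$F=(1+o(1))\,z/\phi(x)\quad\text{uniformly as }z/r(x)\to0,\tag{3.5}$$
$$s^{-1-\gamma}F(sy)\to f(y)\quad\text{locally uniformly in }y\text{ as }s\to0,\tag{3.6}$$
$$|F|\ge c_\kappa r^{1+\gamma}\quad\text{outside }\{|z|<\kappa r(x)\},\text{ for each }\kappa\in(0,\kappa_0).\tag{3.7}$$

Indeed, by scaling and the asymptotics of the leaves, $f=(1+o(1))z_Cr^\gamma/\psi$ as $z_C/r\to0$, where $z_C$ is the signed distance to the cone. Outside $\mathcal T$, the condition $z/r\to0$ forces $r\to0$. Then (H2) gives $z_C=(1+o(1))z$, which proves (3.5). Inside $\mathcal T$, both $F$ and $f$ are $o(r^{1+\gamma})$, which proves (3.6). Property (3.7) follows from the homogeneity of $f$.

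For a flow we put $D(t)=\sup_{M_t}|F|$. When these quantities are small, $D\le Cd$ and $d\le CD^{1/n}$. So exponential and superexponential decay have the same meaning for $d$ and for $D$.

## 4. Proof of the main results

### 4.1. A maximum principle in the inner region

**Lemma 4.1.** *For all $K,\delta>0$ there are $T,s_0>0$ with the following property. Let $s<s_0$ and $|a|\le K$. Suppose that a flow satisfies $F\le as^{1+\gamma}$ on $M_t\cap(\overline B_s\setminus B_{s/2})$ for $t'\le t\le t''$. Suppose also that either $t''-t'\ge Ts^2$, or $F\le as^{1+\gamma}$ on $M_{t'}\cap B_s$. Then*
$$F\le(a+\delta)s^{1+\gamma}\quad\text{on }M_{t''}\cap B_s.$$

*Proof.* Take counterexamples with $T\to\infty$ and $s\to0$. Rescale them parabolically by $s^{-1}$ about $(p_j,t'')$. Along a subsequence, the numbers $a$ converge to a limit, again denoted by $a$. The parts of the supports in $\overline B_s\times[t',t'']$ converge to a closed set $\mathcal Z\subset\overline B_1\times(-\infty,0]$.

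Let $Z$ be the closure of the projection of $\mathcal Z$ to $\mathbb R^{n+1}$. By (3.6), $Z\cap\{f>a\}$ is nonempty and contained in $\overline B_{1/2}$. The points of $\mathcal Z$ with $f>a$ are not limits of points of the initial slices. Hence (MP1) passes to the limit: $h_t\geq\operatorname{tr}_n\nabla^2h$ at every local maximum of $h|_{\mathcal Z}$ where $f>a$.

We claim that (MP2) applies to $Z$ in $\{f>a\}$. Let $h(y)$ have a local maximum on $Z$ at a point $y_0$ of that set. We may assume that the maximum is strict. For $\kappa>0$, maximize $h(y)+\kappa t$ over the part of $\mathcal Z$ above a small closed ball around $y_0$. The maximum is attained, and its spatial position tends to $y_0$ as $\kappa\to0$. There $\operatorname{tr}_n\nabla^2h\le\kappa$, and the claim follows.

Let $m=\max_Zf>a$. If $m\ne0$, put $e=0$. If $m=0$, choose $y_0\in Z\cap C_j$ and a small vector $e$ with $f(y_0-e)>0$. In both cases
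$$m':=\max_Zf(\cdot-e)\ne0.$$
So $Z$ touches the smooth leaf $e+S_{j,m'}$ from one side. By the uniform continuity of $f$ on bounded sets, all contact points lie in $\{f>a\}$ if $e$ is small enough. By (MP2), the contact set is open and closed in the leaf. The leaf is connected and unbounded, whereas $Z$ is bounded. This is a contradiction. ∎

### 4.2. Construction of the barriers

**Lemma 4.2.** *For all $K\ge1$ and $\delta>0$, the following holds for every sufficiently small $\varepsilon>0$. Let $G$ be $N$, or a ball $\overline B_{r_1}(p_j)$ with $1/K\le r_1\le r_0$. Let $V=b(t)-cr^2$, with $b$ smooth, $|b|+|b'|+|c|\le K$, and*
$$V_t-\mathcal LV\ge1/K\quad\text{on }(G\cap\Sigma^\circ)\times[t_1,t_2].$$
*Suppose that a flow satisfies $F\le\varepsilon V$ on $M_{t_1}\cap G$, and on $M_t\cap\partial G$ for $t_1\le t\le t_2$. Then*
$$F\le\varepsilon(V+3\delta)\quad\text{on }M_t\cap G,\quad t_1\le t\le t_2 .$$
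*The same statement holds for $-F$.*

*Proof.* The two sides of $\Sigma$ play symmetric roles, so we treat $F$. We may assume that $\delta<1$ and $\delta|\lambda_1|\le1/(2K)$. We choose first $R$ large and then $\varepsilon$ small.

*Step 1:* **A supersolution in the outer region.** Put $\ell_j=R\varepsilon^{1/(1+\gamma_j)}$. Let $0\le\zeta_j\le1$ be cutoffs with disjoint supports, equal to $1$ on $B_{r_0}(p_j)$. Define
$$W=V+\delta+\delta\sum_j\zeta_j\,(\ell_j/r)^\eta,\qquad \overline w=\varepsilon\phi W.$$
For $\ell/2\le r\le r_0$, (3.2) gives
$$W_t-\mathcal LW\ge\frac1{2K}+c_0\delta\,r^{-2}(\ell/r)^\eta .$$
In the same region $[\overline w]\le C_K\varepsilon\phi$, so (3.4) gives
$$\frac{|Q(\overline w)|}{\varepsilon\phi}\le C_K\,\varepsilon r^{-3-\gamma}\le C_KR^{-1-\gamma}r^{-2}(\ell/r)^\eta.$$
For $r\ge r_0$, the cutoff terms and $Q(\overline w)/\varepsilon$ tend to zero with $\varepsilon$. Consequently
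$$\overline w_t>L\overline w+Q(\overline w)\tag{4.1}$$
along the part of the graph of $\overline w$ in $G'=G\setminus\bigcup_jB_{\ell_j}(p_j)$.

Set $\delta'=(1-2^{-\eta})\delta/8$. Points outside the Fermi neighbourhood count as above or below the graph according to their side of $\Sigma$. By (3.5) and (3.7), for $R$ large and $\varepsilon$ small we have in $G'$
$$F\le\varepsilon(W+\delta')\ \text{ on or below the graph},\qquad F\ge\varepsilon(W-\delta')\ \text{ on or above it}.\tag{4.2}$$
In particular, the flow is strictly below the graph in $G'$ at time $t_1$, and on $\partial G$ at all times.

*Step 2:* **Matching with the inner region.** Suppose that, up to time $t$, the flow is on or below the graph in $\{2\ell\le r\le4\ell\}$. Apply Lemma 4.1 with $s=4\ell$, with error $(4R)^{-1-\gamma}\delta'$, on the interval $[\max(t_1,t-Ts^2),t]$.

The length of this interval tends to zero with $\varepsilon$. So (4.2) gives, on the annulus and throughout the interval,
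$$F\le\varepsilon\big(b(t)+\delta+2^{-\eta}\delta+2\delta'\big).$$
If the interval begins at $t_1$, the same bound holds on $M_{t_1}\cap B_s$ by hypothesis. Lemma 4.1 yields
$$F\le\varepsilon\big(b(t)+2\delta-5\delta'\big)\quad\text{on }M_t\cap B_{4\ell}.\tag{4.3}$$
On $\partial B_\ell$ we have $W=b(t)+2\delta+o(1)$. By (4.2) and (4.3), $M_t$ is strictly below the graph there.

*Step 3:* **Comparison.** Suppose that there is a first time $t_*>t_1$ at which $M_t\cap G'$ has a point on or above the graph. At an interior point of $G'$ the flow cannot be strictly above the graph. It would have no earlier points nearby, and (MP1) would fail for $h=-t$. Hence Step 2 applies at $t_*$ and excludes contact on $\partial B_\ell$.

So the flow touches the graph from below at an interior point. Apply (MP1) to $h=e^{A(z-\overline w)}$ and let $A\to\infty$. This gives $\overline w_t\le L\overline w+Q(\overline w)$, contradicting (4.1).

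Thus the flow stays below the graph, and the lemma follows from (4.2) and (4.3). ∎

Taking $G=N$ and $V=e^{(|\lambda_1|+1)(t-t_1)}$, we obtain for each $T$
$$D(t)\le C_TD(t_1)\quad\text{for }t_1\le t\le t_1+T,\quad\text{provided }D(t_1)\text{ is small}.\tag{4.4}$$

### 4.3. Linearization and regularity

We first describe the initial data needed for Theorem 2.3. Let $v_0$ be a finite sum of eigenfunctions of $\mathcal L$, nonzero at each $p_j$. Put $\sigma_j=|\log\varepsilon|\,\varepsilon^{1/(1+\gamma_j)}$. Define $\Sigma_\varepsilon[v_0]$ to be the leaf $S_{j,\varepsilon v_0(p_j)}$ in $B_{\sigma_j}(p_j)$, and the graph of $\varepsilon\phi v_0$ outside the balls $B_{2\sigma_j}(p_j)$.

In the remaining annuli, $r^{1+\alpha}=o(\varepsilon r^{-\gamma})$. So both pieces are graphs over $\Sigma$ of functions $\varepsilon\phi\,(v_0(p_j)+o(1))$, and we interpolate with a cutoff.

The result is a smooth closed embedded hypersurface. Its area ratios are uniformly bounded, and its area tends to $\mathcal H^n(\Sigma)$ as $\varepsilon\to0$. We call a sequence $\Sigma_{\varepsilon_k}[v_0^k]$ *prepared* if $\varepsilon_k\to0$ and the $v_0^k$ converge, within a fixed finite-dimensional space, to a function $v_0$ as above. By construction, it satisfies (i)–(iii) below at $t=0$, with scale-invariant bounds on all derivatives.

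**Proposition 4.3.** *Let $M^k_t$, $t\ge0$, be flows with $|F|\le C\varepsilon_k$ on $M_0^k$, where $\varepsilon_k\to0$. Suppose that they converge for $t>0$ to the static flow $\Sigma$, with multiplicity one. Along a subsequence, there is a solution $v$ of $v_t=\mathcal Lv$, bounded on bounded time intervals, such that the following hold for every compact $I\subset(0,\infty)$.*

*(i) $\varepsilon_k^{-1}F-v(\cdot,t)\to0$ uniformly on $M_t^k$, $t\in I$.*

*(ii) Let $t_k\in I$, $t_k\to t_*$, $s_k\to0$ and $\varepsilon_ks_k^{-1-\gamma_j}\to\sigma<\infty$. Then the parabolic dilates by $s_k^{-1}$ about $(p_j,t_k)$ converge to the static flow $S_{j,a}$, where $a=\sigma v(p_j,t_*)$. The convergence is smooth, with multiplicity one, on the regular part.*

*(iii) For large $k$ and $t\in I$, the part of $M^k_t$ in $\{r\ge\varepsilon_k^{1/n}\}$ is the graph of a function $w_k$ with $[w_k]\le C_I\varepsilon_k\phi$.*

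*For the flows generated by a prepared sequence, $I$ may contain $0$, and $v=e^{t\mathcal L}v_0$.*

*Proof.* *Step 1:* **Proof of (i).** By (4.4), $|F|\le C_T\varepsilon_k$ for $t\le T$. Over compact subsets of $\Sigma^\circ\times(0,\infty)$, the flows are graphs of functions $w_k$ tending smoothly to zero. By (3.4) and Schauder estimates, $w_k/(\varepsilon_k\phi)$ subconverges smoothly to a solution $v$ with $|v|\le C_T$. By Lemma 3.3, $v$ is continuous at the $p_j$.

Fix $t_0\in(0,T)$ and $\delta\in(0,1)$. Choose a small $\tau$ such that $|v-v(p_j,t_0)|<\delta/2$ for $r\le\tau$ and $|t-t_0|\le\tau$. Put
$$V=v(p_j,t_0)+\delta+2C_T\tau^{-2}(t-t_0)^2+c\,(r_1^2-r^2).$$
By (3.2), we can choose $c$ large, and then $r_1\le\tau$ with $cr_1^2\le\delta$, such that $V_t-\mathcal LV\ge1$ on $B_{r_1}\times[t_0-\tau,t_0+\tau]$.

For large $k$, the flow satisfies $F\le\varepsilon_kV$ on the parabolic boundary of this cylinder. Lemma 4.2 gives $F/\varepsilon_k\le v(p_j,t_0)+6\delta$ on the flow in a fixed neighbourhood of $(p_j,t_0)$. The lower bound is obtained in the same way, and (i) follows by a covering argument.

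*Step 2:* **Proof of (ii).** Let $\Theta$ be the density of $C_j$. The Gaussian area ratios of $\Sigma$ centred at $p_j$ tend to $\Theta$ at small scales. Apply Huisken's monotonicity formula, starting from a fixed small scale, where the flows converge to $\Sigma$. Then let that scale tend to zero. We find that the dilated flows have locally bounded mass, and that each limit flow satisfies
$$\int(4\pi\tau)^{-n/2}e^{-|y|^2/4\tau}\,d\mathfrak m_t\le\Theta\qquad\text{for all }t\text{ and all }\tau>0.\tag{4.5}$$

By (i) and (3.6), the limit is supported in $S_{j,a}$. This leaf has density $\Theta$ at infinity. Letting $\tau\to\infty$ in (4.5) shows that $m\le1$ in Lemma 3.1. It remains to exclude $m\equiv0$.

If $m\equiv0$, let $s_k'\ge s_k$ be the smallest radius for which $M^k_{t_k}$ meets $\partial B_{s_k'}$. Then $s_k'/s_k\to\infty$ and $s_k'\to0$. The dilates by $1/s_k'$ have a nonempty limit supported in $C_j$. By what we have just proved, they converge smoothly to $C_j$ away from the vertex. So $M^k_{t_k}$ meets $\partial B_{s_k'/2}$, a contradiction.

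*Step 3:* **Proof of (iii).** Since $1+\gamma_j<n$, any scales $s_k\ge\varepsilon_k^{1/n}$ have $\sigma=0$. By (ii), the flow in this region is a graph $w_k$, and $w_k/r$ tends to zero in all scale-invariant norms. Thus (3.4) is a small perturbation of the linear equation. By (3.5), $|w_k|\le C\varepsilon_k\phi$. Rescaled Schauder estimates give (iii).

*Step 4:* **Prepared sequences.** We use pseudolocality [CY]: if smooth initial hypersurfaces converge smoothly, with multiplicity one, near a point, then so do the flows in a smaller neighbourhood, up to the initial time and for a definite short time.

Hence $w_k/(\varepsilon_k\phi)$ converges up to $t=0$ on compact subsets of $\Sigma^\circ$. The limit is $e^{t\mathcal L}v_0$, which is continuous on $\Sigma\times[0,\infty)$. The barrier of Step 1 now applies on $[0,\tau]$ with $t_0=0$, because the required inequality holds on the initial slice.

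In Step 2, if $t_k\to0$, apply the monotonicity formula from time $0$. At the relevant scales, the Gaussian ratios of the initial data converge to those of a leaf or of the cone. These are at most $\Theta$, so (4.5) persists. If $t_k/s_k^2$ stays bounded, pseudolocality for the dilated flows gives smooth convergence up to their initial time. In Step 3, use Schauder estimates up to $t=0$. ∎

The nonlinear errors are smaller than the solution by a power. Fix a smooth cutoff $\zeta$, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$.

**Lemma 4.4.** *Let $\varepsilon(t)=\varepsilon e^{-\lambda t}$ be small, with $\lambda>0$, and put $s(t)=\varepsilon(t)^{1/(2n)}$. Suppose that over $\{r\ge s(t)\}$ a flow is a graph with $[w]\le C\varepsilon(t)\phi$. Then $y=\zeta(r/s(t))\,w/\phi$ satisfies*
$$\|y_t-\mathcal Ly\|_1\le C\varepsilon(t)^{1+\theta},\qquad\theta:=\min_j\beta_j/(2n).$$

*Proof.* The terms containing derivatives of the cutoff are $O(\varepsilon(t)s^{-2})$. They are supported in annuli of measure $O(s^{\beta_j+2})$. By (3.4), the remaining term $\zeta Q(w)/\phi$ is $O(\varepsilon(t)^2s^{-3-\gamma})$. This is $O(\varepsilon(t)^{3/2})$, since $3+\gamma\le n$. ∎

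### 4.4. Proofs of Theorem 2.1 and Corollary 2.2

*Proof of Theorem 2.1.* We apply Proposition 4.3 to translates of the flow by times $t_k\to\infty$. If $D$ vanishes at some time, it vanishes afterwards by (4.4). So we may assume $D>0$.

*Step 1:* **Exponential decay.** Suppose that $0$ is not an eigenvalue, and put $D^*(t)=\sup_{t'\ge t}D(t')$. With $\varepsilon_k=D^*(t_k)$, any limit $v$ satisfies $|v|\le1$ for all $t>0$. So it has no component along a negative eigenvalue.

By Lemma 3.3, $\|v(T)\|_\infty\le1/4$ for some $T$ depending only on $\Sigma$. Hence $D(t+T)\le D^*(t)/2$ for all large $t$. It follows that $D^*(t+T)\le D^*(t)/2$, so the decay is exponential.

*Step 2:* **Expansion in $L^1$.** Assume that the decay is not superexponential. Then
$$\Lambda:=\liminf_{t\to\infty}\,t^{-1}\log(1/D(t))\in(0,\infty).$$
Choose $\Lambda'$ and $\kappa$ with $\Lambda'<\Lambda<\kappa<(1+\theta)\Lambda'$. By Proposition 4.3(iii), Lemma 4.4 applies for large $t$ with $\varepsilon(t)=e^{-\Lambda't}$.

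Integrate the equations for the finitely many components of $P_\kappa y$, and use Duhamel's formula and (3.3) for the rest. This gives
$$y(t)=\sum_{\lambda_i<\kappa}e^{-\lambda_it}v_i+O(e^{-\kappa t})\quad\text{in }L^1,\tag{4.6}$$
where $v_i$ lies in the $\lambda_i$-eigenspace of $-\mathcal L$.

*Step 3:* **Uniform expansion.** For every $\delta>0$ and all large $t$,
$$D(t+2)\le\delta D(t)+C\|y(t+1)\|_1.\tag{4.7}$$
Indeed, take $\varepsilon_k=D(t_k)$. Along a subsequence, Proposition 4.3(i), Lemma 3.3 and Fatou's lemma give
$$\limsup\frac{D(t_k+2)}{\varepsilon_k}\le\|v(2)\|_\infty\le C\|v(1)\|_1\le C\liminf\frac{\|y(t_k+1)\|_1}{\varepsilon_k}.$$

Iterating (4.7) with $\delta<e^{-2\omega}$ shows that $\|y\|_1=O(e^{-\omega t})$ implies $D=O(e^{-\omega t})$. As $\kappa>\Lambda$, the sum in (4.6) cannot vanish. Let $e^{-\lambda t}v_*$ be its leading term. Since $\|y\|_1\le CD\to0$, we have $\lambda>0$. Moreover $D=O(e^{-\lambda t})$.

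Now use Proposition 4.3 with $\varepsilon_k=e^{-\lambda t_k}$. By (4.6), the limit is always $e^{-\lambda t}v_*$. Therefore
$$\sup_{M_t}\big|e^{\lambda t}F-v_*\big|\to0 .$$
Assertions (i) and (ii) follow, with $u=\phi v_*$ and $s_k=\rho_j(t_k)$.

*Step 4:* **The curvature.** Let $a_j\ne0$. Proposition 4.3(ii), applied at all scales $s_k\ge\rho_j(t_k)$, shows that the flow is smooth in $B_{r_0}$ for large $t$, with $r\ge c\rho_j$ and $|A|\le C/r$. So $\rho_j|A|\le C/R$ outside $B_{R\rho_j}$. Inside that ball we have smooth convergence to the leaf. Letting $R\to\infty$ gives the formula for $\sup|A|$.

*Step 5:* **The mean curvature.** We claim that $h=e^{\lambda t}r^{\gamma+\eta}|H|$ is bounded on $M_t\cap\overline B_{r_0}$ for $t\ge t_0$, with $t_0$ large. This gives $|H|\le C\rho_j^{1-\eta}\to0$.

By (i), $h$ is bounded away from $p_j$. If the claim fails, choose $(X_k,t_k)$ maximizing $h$ over the times $t_0\le t\le t_k$, with $h(X_k,t_k)\to\infty$. Then $t_k\to\infty$ and $s_k=r(X_k)\to0$. Dilate by $s_k^{-1}$, and recall that
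$$(\partial_t-\Delta)H=(|A|^2+\mathrm{Ric}(\nu,\nu))H.$$
The functions $H/H(X_k,t_k)$ subconverge to a nonzero ancient solution of
$$U_t=\Delta U+|A|^2U,\qquad |U|\le|y|^{-\gamma-\eta},$$
on the regular part of some $S_{j,a}$.

If $a\ne0$, then $\Psi=|y\cdot\nu|$ is a positive Jacobi field comparable to $|y|^{-\gamma}$. So $U/\Psi\to0$ at spatial infinity, uniformly in time. After passing to a limit of time translates, $U/\Psi$ attains a positive maximum. This contradicts the strong maximum principle.

If $a=0$, take $\Psi=r^{-\gamma-\eta}\psi$, a strict supersolution by (2.1). After passing to a limit of time translates and dilates, $U/\Psi$ again attains a positive maximum. This is impossible. ∎

*Proof of Corollary 2.2.* Consider two disjoint flows converging to $\Sigma$, with graph functions $w<w'$. Suppose that Theorem 2.1 gives $\lambda=\lambda_1$ for neither. Then $U=w'-w$ is $O(e^{-\lambda_2t})$ on compact subsets of $\Sigma^\circ$.

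Fix $\kappa\in(\lambda_1,\lambda_2)$. Choose $s$ so small that the first Dirichlet eigenvalue on $\{r>s\}$ is less than $\kappa$. Its eigenfunction $\phi_s$ has nonzero gradient on the boundary. So for $p>1$ close to $1$,
$$(L+\kappa)\phi_s^p\ge c\,\phi_s^{p-2}\big(\phi_s^2+|\nabla\phi_s|^2\big)\ge c'\phi_s^{p-2}.$$

The positive function $U$ solves a linear equation $U_t=L_tU$, whose coefficients converge uniformly on $\{r\ge s\}$ to those of $L$. Since $(L_t-L)\phi_s^p=o(1)\phi_s^{p-2}$, the function $e^{-\kappa t}\phi_s^p$ is a subsolution for large $t$. Hence $U\ge ce^{-\kappa t}\phi_s^p$, a contradiction.

So one of the two flows has $\lambda=\lambda_1$, and then all its $a_j$ are nonzero. This proves (i). For (ii), take the static flow $\Sigma$ as the second flow. ∎

### 4.5. Proofs of Theorem 2.3 and Corollary 2.4

*Proof of Theorem 2.3.* Let $\phi v_*$ be the given eigenfunction. Put $P=P_\lambda$, and let $E$ be its finite-dimensional range. Fix $\delta>0$ so small that
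$$h\in E,\ \|h\|_2\le3\delta\quad\Longrightarrow\quad\|h\|_\infty\le\tfrac12\min\{1,|v_*(p_1)|,\dots,|v_*(p_J)|\}.$$
For $h\in E$ with $\|h\|_2\le\delta$, consider the flow generated by $\Sigma_\varepsilon[v_*+h]$. Put $\varepsilon(t)=\varepsilon e^{-\lambda t}$. Let $T_1\in[0,\infty]$ be the supremum of the times up to which
$$D(t)\le(\|v_*\|_\infty+1)\,\varepsilon(t).$$
Below, $o(1)$ refers to $\varepsilon\to0$, uniformly in $h$ and in $t\in[0,T_1+1)$.

*Step 1:* **Estimates before $T_1+1$.** Take any sequence of such flows with $\varepsilon\to0$, and times $t_k<T_1+1$. Restart the flows at time $0$ if $t_k\le2$, and at time $t_k-1$ otherwise. By (4.4), any limit is supported in $\Sigma$. Its mass is at most $\mathcal H^n(\Sigma)$. By Lemma 3.1, it is either the static flow $\Sigma$ or empty.

It cannot be empty. For bounded $t_k$, this follows from pseudolocality and Lemma 3.1. Otherwise, translate to the first time at which the flow misses a fixed open ball centred on $\Sigma^\circ$. The resulting limit would be neither empty nor $\Sigma$.

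Thus Proposition 4.3 applies to every such sequence. By its part (iii) and Lemma 4.4, for small $\varepsilon$ the function $Y=y/\varepsilon(t)$ is defined on $[0,T_1+1)$, and
$$\|Y_t-(\mathcal L+\lambda)Y\|_1\le C\varepsilon^\theta e^{-\theta\lambda t},\qquad\|Y(0)-v_*-h\|_1=o(1).\tag{4.8}$$
By (3.3) with $\kappa=\lambda$ and Duhamel's formula, $\|(1-P)Y-v_*\|_1=o(1)$.

Along any sequence as above, the uniform limit of $F/\varepsilon(t_k)$ in Proposition 4.3(i) is also the $L^1$ limit of $Y(t_k)$. Therefore
$$\sup_{M_t}\big|F/\varepsilon(t)-v_*-PY(t)\big|=o(1).\tag{4.9}$$

Suppose that $\|PY\|_2\le3\delta$ on $[0,t]$, where $t<T_1+1$. Then (4.9) gives $t\le T_1$. Moreover, $v_*+PY$ stays away from zero at each $p_j$. By Proposition 4.3(ii), the flow is smooth on $[0,t]$ if $\varepsilon$ is small. On this interval it is the classical solution, and it depends continuously on $h$.

*Step 2:* **Choice of $h$.** All eigenvalues of $\mathcal L+\lambda$ on $E$ are positive. By (4.8), for small $\varepsilon$,
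$$\frac d{dt}\|PY\|_2>0\qquad\text{whenever }\delta/2\le\|PY\|_2\le3\delta.\tag{4.10}$$
Fix such an $\varepsilon$.

Suppose that for every $h$, the norm $\|PY\|_2$ reaches $2\delta$ at a first time $T(h)$. By Step 1 and (4.10), $T(h)$ is continuous. So $h\mapsto\frac12PY(T(h))$ maps the ball $\{\|h\|_2\le\delta\}$ continuously to its boundary. For $h$ on the boundary, $PY(0)$ is close to $h$, and $PY$ does not vanish on $[0,T(h)]$ by (4.10). The restriction of the map to the boundary is therefore homotopic to the identity. This contradicts Brouwer's theorem.

Hence, for some $h$, we have $\|PY\|_2<2\delta$ throughout $[0,T_1+1)$. By Step 1, $T_1=\infty$. The flow is smooth and embedded for all time, and converges to $\Sigma$ with multiplicity one. By (4.9), Theorem 2.1 applies with the eigenvalue $\lambda$ and with all $a_j\ne0$. This gives (2.2).

If $\lambda=\lambda_1$, then $E=\{0\}$ and no choice is needed. The properties of prepared sequences that we used persist under $C^\infty$ perturbations that are sufficiently small in terms of $\varepsilon$. So for small $\varepsilon$, the conclusion holds on a neighbourhood of $\Sigma_\varepsilon[v_*]$. ∎

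*Proof of Corollary 2.4.* In normal coordinates at either pole, $\Sigma=(C\times\mathbb R)\cap\mathbb S^{n+1}$ coincides with $C$. So (H1)–(H3) hold. If $\vartheta\in(0,\pi)$ is the polar angle and $\Gamma$ is the link of $C$, then
$$L=\partial_\vartheta^2+(n-1)\cot\vartheta\,\partial_\vartheta+\frac{\Delta_\Gamma+|A_\Gamma|^2}{\sin^2\vartheta}+n .$$
By (2.1), $(\Delta_\Gamma+|A_\Gamma|^2)\psi=\gamma(n-2-\gamma)\psi$. A direct computation gives
$$\phi=(\sin\vartheta)^{-\gamma}\psi,\qquad\lambda_1=-(1+\gamma)(n-\gamma).$$
On functions of $\vartheta$,
$$\mathcal Lv=v''+(n-1-2\gamma)\cot\vartheta\,v'-\lambda_1v .$$
The Gegenbauer polynomial in $\cos\vartheta$ of degree $k$ and index $(n-1-2\gamma)/2$ is nonzero at both poles. It is an eigenfunction of $-\mathcal L$ with eigenvalue
$$k(k+n-1-2\gamma)+\lambda_1=(k-1-\gamma)(k+n-\gamma).$$
This is positive for $k>1+\gamma$, and Theorem 2.3 applies. ∎
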